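\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\K{\mathcal{K}}
\newcommand\eps{\varepsilon}
\newcommand\str{\operatorname{str}}
\newcommand\GR{\operatorname{GR}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}[theorem]{Open Problem}

\title{Point Probabilities of High Rank Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the probability that a polynomial of degree $d$ in independent real random variables takes a prescribed value. We show that, once the \emph{off-diagonal strength} of the polynomial exceeds a constant depending only on $d$, this probability is $O_d(p^d)$, where $p$ bounds the atoms of the variables. Such a polynomial therefore has $O_d(N^{n-d})$ zeros on every product of $n$ real sets of size $N$, which is the order of magnitude that the circle method gives for intervals. We also prove the bound $O(n^{-d/2})$ for polynomials of robustly large strength in random signs, which settles a conjecture of Jin, Kwan, Sauermann, and Wang in a stronger form. All of these bounds are optimal up to constant factors.
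\end{abstract}

\maketitle

\section{Introduction}

The Schwartz--Zippel lemma states that a non-zero polynomial $f$ of degree $d$ has at most $dN^{n-1}$ zeros on a grid $A_1\times\dots\times A_n$ with $|A_i|=N$. For most polynomials one expects far fewer. If $f$ has integer coefficients and $A_i=[N]:=\{1,\dots,N\}$, then $f$ takes $O_f(N^d)$ values, so a typical value should be taken about $N^{n-d}$ times. Birch \cite{Birch} and Schmidt \cite{Schmidt} confirmed this heuristic for forms of large rank. Their proofs use rational approximation and the geometry of numbers, and so depend on the sets $A_i$ being intervals.

In this paper, we prove the same upper bound for arbitrary sets of real numbers. Two obstructions must be excluded. A product $x_1g$ has $N^{n-1}$ zeros as soon as $0\in A_1$. The form $x_1^d+\dots+x_n^d$, although non-singular, takes only $O_n(N)$ values on the $d^{th}$ roots of $1,\dots,N$. For $f\in\R[x_1,\dots,x_n]$ of degree at most $d$, we therefore define the \emph{off-diagonal strength} $\str(f)$ to be the least $r$ for which
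\[f=g_1h_1+\dots+g_rh_r+f_0,\]
where $g_i,h_i$ are real forms of positive degrees adding up to $d$, and every monomial of $f_0$ involves fewer than $d$ distinct variables. Our results bear on two lines of research, which we now describe.

\subsection{Polynomials on Cartesian products}
Elekes and R\'onyai \cite{ER} and Elekes and Szab\'o \cite{ES} showed that the trivial bounds on the number of values and zeros of a polynomial can be improved by a power of $N$, unless the polynomial comes from a group. For real polynomials that do not, Solymosi and Zahl \cite{SZ} obtained $\Omega(N^{3/2})$ values in two variables and $O(N^{12/7})$ zeros in three. Chernikov, Peterzil, and Starchenko \cite{CPS} obtained $O(N^{n-4/3})$ zeros in $n\ge4$ variables. Jahn and Raz \cite{JR} proved an expansion exponent that increases with a suitable notion of rank, but stays below $5/2$. The exponent $d$ is known for particular polynomials: Garaev and Konyagin \cite{GK} constructed a form of degree $d$ in $d+2$ variables that takes $\Omega(|A|^d)$ values on every finite $A\subset\mathbb C$.

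\subsection{The polynomial Littlewood--Offord problem}
In the opposite regime, $n$ is large and the variables are independent random signs. If $f$ has $\Omega(n^d)$ non-zero coefficients, then its point probabilities are $O(n^{-1/2})$. This was proved up to a factor $n^{o(1)}$ by Meka, Nguyen, and Vu \cite{MNV}, for $d=2$ by Kwan and Sauermann \cite{KS}, and recently in general \cite{Greb}. Costello \cite{Cos} conjectured the much stronger bound $n^{-d/2+o(1)}$ for polynomials that are far from reducible. This fails for $d\ge3$, as Kwan, Sah, and Sawhney showed in the appendix of \cite{JKSW}. Jin, Kwan, Sauermann, and Wang \cite[Conjecture 1.14]{JKSW} conjectured that it does hold when $f$ is far from every sum of $k$ products, for some $k$ depending only on $d$. They proved the bound $n^{-1+2/k}$ for quadratics that are far from having rank below $2k^2$ \cite[Theorem 1.11]{JKSW}.

\subsection{Our contributions}
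For a real random variable $\xi$, write $\rho(\xi):=\sup_a\P[\xi=a]$. Our first result is the following.

\begin{theorem}\label{thm:main}
For every $d\ge2$ there are constants $r,C$ with the following property. Let $f\in\R[x_1,\dots,x_n]$ have degree $d$ and $\str(f)\ge r$. If $\xi_1,\dots,\xi_n$ are independent real random variables with $\rho(\xi_i)\le p$, then
\[\rho\big(f(\xi_1,\dots,\xi_n)\big)\le Cp^d.\]
\end{theorem}

\begin{corollary}
If $f$ is as above and $A_1,\dots,A_n\subset\R$ have size $N$, then $f$ has at most $CN^{n-d}$ zeros, and takes at least $N^d/C$ values, on $A_1\times\dots\times A_n$.
\end{corollary}

No factor $N^\eps$ or $\log N$ is lost, and the constants do not depend on $n$, on the coefficients, or on the sets. The exponent $d$ cannot be improved for any $f$ with integer coefficients, as $A_i=[N]$ shows. Second, when the strength is robustly large, we also obtain the optimal dependence on $n$.

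\begin{theorem}\label{thm:LO}
For every $d\ge2$ there is an $r$ such that, for every $\alpha\in(0,1)$, the following holds with some $C=C(d,\alpha)$. Let $f\in\R[x_1,\dots,x_n]$ have degree $d$, and suppose that $\str(f)$ cannot be brought below $r$ by changing at most $\alpha n^d$ coefficients. If $\xi_1,\dots,\xi_n$ are independent real random variables with $\rho(\xi_i)\le p\le 1/2$, then
\[\rho\big(f(\xi_1,\dots,\xi_n)\big)\le C\,(p/\sqrt n)^d.\]
\end{theorem}

\begin{corollary}\label{cor:JKSW}
For every $d\ge2$ there is a $k$ with the following property. Let $\alpha>0$, and let $f$ be a polynomial of degree $d$ in $n$ variables over $\R$ or $\mathbb C$. Then either $f$ differs in at most $\alpha n^d$ coefficients from a sum of at most $k$ reducible forms of degree $d$ over the same field, or its point probabilities on $\{\pm1\}^n$ are $O_{d,\alpha}(n^{-d/2})$.
\end{corollary}

To deduce the corollary, apply Theorem \ref{thm:LO} with $\alpha/3$ to the real and imaginary parts of $f$, and note that only $O_d(n^{d-1})$ monomials involve fewer than $d$ variables. This proves \cite[Conjecture 1.14]{JKSW} without the factor $n^{o(1)}$. By Chebyshev's inequality, every polynomial with bounded integer coefficients has a point probability $\Omega(n^{-d/2})$.

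Both theorems follow from a bound on arbitrarily small moments of a multilinear exponential sum (Theorem \ref{thm:moment}), which takes the place of the division into major and minor arcs. We have not tried to optimize $r$. The proof uses the order on $\R$, and it treats a single equation, so the following remains.

\begin{open}
Extend Theorem \ref{thm:main} to complex random variables, and to systems of $R$ polynomials with the bound $O(p^{Rd})$.
\end{open}

\subsection{Remainder of paper}
Section \ref{sec:tensors} reduces both theorems to Theorem \ref{thm:moment}. Section \ref{sec:sums} shows that sums of values of multilinear forms stay anti-concentrated after conditioning on a rare event. Section \ref{sec:groups} replaces the given random variables by uniform ones on sets of small doubling. Section \ref{sec:large} proves Theorem \ref{thm:moment}.

\section{From Polynomials to Tensors}\label{sec:tensors}

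In this section we state the moment bound and derive our main theorems from it.

\subsection{Characters and bias}
If $\rho(\xi)\le p$, then the law of $\xi$ is an average of uniform laws on sets of size $N=\lfloor1/p\rfloor$. Indeed, one may take the quantiles of $\xi$ at $(\theta+j)/N$, $0\le j<N$, with $\theta$ uniform in $(0,1)$. We may therefore assume that all random variables are finitely supported.

Fix a countable field $\F\subset\R$ containing all supports and coefficients. Let $\mu$ be the Haar probability measure on the compact group of characters $\chi$ of the discrete group $(\F,+)$, so that $\int\chi(a)\,d\mu=\mathbf 1[a=0]$.

A \emph{difference vector} is a vector $U=x-x'$, where $x$ has independent coordinates $x_c$ and $x'$ is an independent copy of $x$. It is \emph{$p$-spread} if $\rho(x_c)\le p$ for all $c$. We identify a tensor $T$ with a multilinear form, and refer to its vector arguments as \emph{directions}. The coefficients $v_c$ of the variables in one direction are the \emph{slices} of $T$; they are multilinear forms in the other directions. Given independent difference vectors $U=(U_j)_j$, one for each direction, the \emph{bias} of $T$ is
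\begin{equation}\label{eq:bias}
b_T(\chi):=\E\,\chi(T(U))=\E\prod_c\big|\E_{x_c}\chi(v_cx_c)\big|^2 .
\end{equation}
The second expression is valid in every direction. It shows that $0\le b_T\le1$, and that passing to a subtensor (setting variables to zero) can only increase the bias.

The \emph{geometric rank} $\GR(T)$ is the codimension of the common complex zero set of the slices. Kopparty, Moshkovitz, and Zuiddam \cite{KMZ} proved that it does not depend on the direction, is subadditive, and does not increase under linear substitutions in each direction, and that $\{\GR<r\}$ is Zariski closed.

\begin{theorem}\label{thm:moment}
For every $d\ge2$ and $q\in(0,1]$ there are $r,C$ such that every $d$-linear form $T$ with $\GR(T)\ge r$, evaluated at independent $p$-spread difference vectors, satisfies
\[\int b_T(\chi)^q\,d\mu\le Cp^d.\]
\end{theorem}

\subsection{Finding subtensors}
For distinct $i_1,\dots,i_d$, let $a(i_1,\dots,i_d)$ be the coefficient of $x_{i_1}\cdots x_{i_d}$ in $f$. A \emph{$t$-frame} is an injection $[d]\times[t]\to[n]$. It picks out a $t\times\dots\times t$ subarray of $a$. The next proof adapts an argument of Draisma and Karam \cite{DK}.

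\begin{lemma}\label{lm:frames}
For all $d,r_0$ there are $w,r$ such that the following holds for every $\alpha\in[0,1)$. If $\str(f)$ cannot be brought below $r$ by changing at most $\alpha n^d$ coefficients, then the proportion of $w$-frames of geometric rank at least $r_0$ exceeds $\alpha^w$.
\end{lemma}

\begin{proof}
The unit diagonal tensor of side $r_0$ has geometric rank $r_0$. Hence some non-zero real homogeneous polynomial $P$, of degree $w$ say, vanishes on all tensors of side $r_0$ with $\GR<r_0$. Let $y_{e^1}\cdots y_{e^w}$ be one of its monomials, where $e^t\in[r_0]^d$. Given a tensor of side $w$, apply in direction $j$ the linear map sending the $t^{th}$ basis vector to $z_{jt}$ times the basis vector numbered $e^t_j$. Evaluate $P$ on the result, and let $P_w$ be the coefficient of $\prod_{j,t}z_{jt}$.

The polynomial $P_w$ vanishes when $\GR<r_0$, and each of its monomials uses each index in each direction exactly once. Evaluating at the unit diagonal tensor shows that the monomial $\prod_ty_{t\dots t}$ occurs. Put $P_{t-1}=\partial P_t/\partial y_{t\dots t}$. Then $P_t$ is a polynomial on tensors of side $t$, $P_0$ is a non-zero constant, and
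\[P_t=y_{t\dots t}P_{t-1}+R_t,\]
where in each monomial of $R_t$ the $d$ occurrences of the index $t$ are divided among at least two variables.

Take $r=(w!)^{d-1}+dw+1$. Since $\str(f)\le n$, we have $n>dw$. Let $\beta_t$ be the proportion of $t$-frames with $P_t\ne0$, so that $\beta_0=1$. It suffices to show that $\beta_t>\alpha\beta_{t-1}$ for all $t\le w$. At the first failure, some $(t-1)$-frame has $P_{t-1}\ne0$, while $P_t=0$ on all but a proportion $\alpha$ of its extensions. Solve $P_t=0$ for $y_{t\dots t}$. For all but $\alpha n^d$ tuples $i$ of distinct indices outside the frame, we obtain $a(i)=a'(i)$, where $a'$ is a sum of at most $(w!)^{d-1}$ terms of the form $a_1(i_J)a_2(i_{J^c})$ with $\emptyset\ne J\subsetneq[d]$.

Extend the functions $a_1,a_2$ by zero. Replace the coefficients of the square-free monomials of degree $d$ outside the frame by those of $\frac1{d!}\sum_ia'(i)x_{i_1}\cdots x_{i_d}$. This changes at most $\alpha n^d$ coefficients. The monomials meeting the frame account for at most $dw$ further products, so the new polynomial has $\str<r$, a contradiction.
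\end{proof}

We call forms $v_1,\dots,v_m$ \emph{regular} if their common complex zero set has codimension $m$. Every subfamily is then regular. A \emph{$K$-ary tree} in a $d$-linear form consists of $K$ disjoint sets of indices in the first direction, for each of these $K$ disjoint sets of indices in the second direction, and so on. Its \emph{leaves} are the resulting $K^d$ subtensors. We write $b^{(K)}$ for the bias after every $x_c$ is replaced by a sum of $K$ independent copies of itself.

\begin{lemma}\label{lm:tree}
Let $T$ be $d$-linear and $D=d-1$.
\begin{enumerate}
\item[(a)] If $\GR(T)>mD^m$, then $T$ has a subtensor in at most $m+mD^m$ variables whose slices in the first direction are $m$ regular forms.
\item[(b)] If $\GR(T)\ge K^dr$, then $T$ has a $K$-ary tree whose leaves all have $\GR\ge r$.
\item[(c)] For every $K$-ary tree and $q>0$, some leaf $T'$ has $\int b_T^q\,d\mu\le\int(b^{(K)}_{T'})^q\,d\mu$.
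\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $j<m$ regular slices have been chosen. Their zero set has at most $D^j$ components, each of codimension $j$. If every slice vanished on some component, subadditivity would give $\GR(T)\le jD^j$. So the family can be extended to length $m$. The resultant of $v_1\circ g,\dots,v_m\circ g$, for a linear map $g$ defined on $\mathbb C^m$, is then a non-zero polynomial of degree $mD^m$ in the entries of $g$. Keep only the variables whose rows of $g$ occur in one of its monomials. The resultant stays non-zero, so the slices stay regular.

(b) One slice changes the geometric rank by at most one. So we can split off a set of slices of rank exactly $K^{d-1}r$, and by subadditivity we can do so $K$ times. Continue in the next direction.

(c) Group the factors in \eqref{eq:bias} according to the $K$ index sets, discard the other factors, and apply H\"older's inequality. Raising a factor to the power $K$ replaces $x_c$ by a sum of $K$ copies. After all directions are treated, $b_T$ is bounded by the geometric mean of $b_{T'}^{(K)}$ over the leaves. Apply H\"older's inequality once more, with respect to $\mu$.
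\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:LO}}
We may assume that each $\xi_i$ is uniform on $N=\lfloor1/p\rfloor$ points. Let $T$ be the subarray of $a$ on any $d$ disjoint sets of indices. Condition on the remaining variables and apply the Cauchy--Schwarz inequality once for each set. This is Weyl differencing, and it gives $|\E\chi(f(\xi))|^{2^d}\le b_T(\chi)$. Therefore
\begin{equation}\label{eq:weyl}
\rho(f(\xi))\le\int|\E\chi(f(\xi))|\,d\mu\le\int b_T^{\,q}\,d\mu,\qquad q=2^{-d}.
\end{equation}
Let $r_0$ be the rank that Theorem \ref{thm:moment} requires for this $q$, and take $w,r$ from Lemma \ref{lm:frames}. That lemma with $\alpha=0$ supplies $T$ with $\GR(T)\ge r_0$, and Theorem \ref{thm:main} follows.

For Theorem \ref{thm:LO}, let $L=\lfloor n/(dw)\rfloor$ and choose at random $dL$ disjoint blocks of $w$ indices, $L$ for each direction. For some choice, at least $\alpha^wL^d$ of the resulting frames have $\GR\ge r_0$. View these frames as a subset of $[L]^d$. Working from the last coordinate to the first, delete every prefix with fewer than $\alpha^wL/d$ surviving one-step extensions. Each of the $d$ rounds deletes fewer than $\alpha^wL^d/d$ frames, so a $K$-ary tree survives with $K=\Omega_{d,\alpha}(n)$. By Kesten's inequality \cite{Kes}, a sum of $K$ independent variables, each uniform on $N\ge2$ points, has $\rho=O(1/(N\sqrt K))$. Now combine \eqref{eq:weyl}, Lemma \ref{lm:tree}(c), and Theorem \ref{thm:moment}. \qed

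\section{Sums of Values of Multilinear Forms}\label{sec:sums}

We first bound large moments of the bias. We then prove that, for a long regular family, the resulting anti-concentration nearly survives conditioning on an event of small probability.

\subsection{Bounding large moments}

\begin{lemma}\label{lm:SP}
There are absolute constants $c,C>0$ with the following property. Let $\kappa\in(0,1]$, and let $y,z$ be independent with $\rho(y)\le p_1$, $\rho(z)\le p_2$, and $p_1,p_2\le c\kappa^8$. Then
\[\mu\{\chi:|\E\chi(yz)|\ge\kappa\}\le C\kappa^{-17}p_1p_2.\]
\end{lemma}

\begin{proof}
Write both laws as averages of uniform laws. For each $\chi$ in question, a proportion at least $\kappa/2$ of the pairs of uniform laws has $|\E\chi(yz)|\ge\kappa/2$. So it suffices to prove the bound $O(\kappa^{-16}/Q)$ when $y,z$ are uniform on sets $A,B$ and $Q=|A||B|$.

For $\tau\ne0$, let $r(\tau)=r(-\tau)$ count the ordered pairs of distinct points of $A\times B$ that span a line of slope $\tau$. Such a line has at most $\sqrt Q$ points of $A\times B$. By the Szemer\'edi--Trotter theorem \cite{ST}, at most $O(Q^2/j^3)$ of these lines have $j\ge2$ or more points. Lines with at most $M/2$ points contribute at most $MQ/2$ to each $r(\tau)$. Hence, for $M\ge4$,
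\begin{equation}\label{eq:ST}
\sum_{\tau:\,r(\tau)>MQ}r(\tau)=O(Q^2/M).
\end{equation}

Let $\alpha=y-y'$, $\beta=z-z'$, and $\Phi_{\alpha,\beta}(\chi)=|\E_{a\in A}\chi(\beta a)|^2\,|\E_{b\in B}\chi(\alpha b)|^2$. If $|\E\chi(yz)|\ge\kappa$, then $\E_{\alpha,\beta}\Phi_{\alpha,\beta}(\chi)\ge\kappa^8$ by Cauchy--Schwarz. Let $M$ be a large multiple of $\kappa^{-8}$. By \eqref{eq:ST}, outside an event of probability $\kappa^8/2$ we have $\alpha\beta\ne0$ and $r(\beta/\alpha)\le MQ$. In that case
\[\int\Phi_{\alpha,\beta}\,d\mu=\frac1Q+\frac{r(\beta/\alpha)}{Q^2}\le\frac{M+1}Q.\]
The measure in question is therefore at most $2\kappa^{-8}(M+1)/Q$.
\end{proof}

\begin{lemma}\label{lm:start}
For every $D\ge1$ there are $k_0,C$ such that the following holds for every non-zero $D$-linear form $v$ in independent $p$-spread difference vectors $U$.
\begin{enumerate}
\item[(a)] $\int b_v^{2k_0}\,d\mu\le Cp^D$.
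\item[(b)] If $z$ is independent of $U$ and $\rho(z)\le p\le\kappa^C/C$, then
\[\mu\{\chi:|\E\chi(zv(U))|\ge\kappa\}\le C\kappa^{-C}p^D\rho(z).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear for $D=1$. Assume (a) for $D$, and let $y$ be the alternating sum of $2k_0$ independent copies of $v(U)$. Then $\rho(y)\le Cp^D$, and $\E\chi(yz)\ge|\E\chi(zv(U))|^{2k_0}$ by Jensen's inequality. So Lemma \ref{lm:SP} gives (b) for $D$.

For (a) in degree $D+1$, pass to a subtensor with one non-zero entry. Part (b) gives $\mu\{b_v\ge\kappa\}\le C'\kappa^{-C'}p^{D+1}$ when $p\le\kappa^C/C$. For large $C'$ the same bound is trivial for all other $\kappa$. Integrate, taking $2k_0>C'$.
\end{proof}

\subsection{A shrinking lemma}
The next lemma plays the role of Davenport's shrinking lemma \cite{Dav}, with size measured by position in an ordered set. Cutting each factor of a grid into intervals is a familiar way to prove the Szemer\'edi--Trotter theorem for Cartesian products; see \cite{SolT}. We also use the Schwartz--Zippel lemma for varieties (see, for example, \cite{BT}): if $v_1,\dots,v_m$ are regular and $u$ has independent coordinates with $\rho\le p$, then $\P[v(u)=0]=O(p^m)$. In this subsection and the next, implied constants may depend on the number of variables.

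\begin{lemma}\label{lm:shrink}
Let $v=(v_1,\dots,v_m)$ be regular $D$-linear forms, and let $u$ have independent coordinates with $\rho\le p$. Let $y$ be independent of $u$ and uniform on $W=W_1\times\dots\times W_m$, where $W_i\subset\R$ and $1\le|W_i|\le Q$. Then, for every $c\in\R^m$,
\[\theta:=\P[y+c+v(u)\in W]=O\big((Qp^D)^{m/(D2^D)}\big).\]
\end{lemma}

\begin{proof}
Let $M=\lceil Q^{1/D}\rceil$. We may assume $Mp\le1$, since otherwise the claim is trivial. Let $z\in\R^\ell$ be the part of $u$ in one direction. Cut the support of each coordinate of $z$ into intervals of probability between $1/M$ and $3/M$. Cut each $W_i$ into at most $M$ intervals of size at most $\lceil|W_i|/M\rceil$. We refer to products of these intervals as boxes.

Fix $y$ and the other directions, so that $v(u)=Lz$ with $L$ linear. The cuts in the coordinates of $z$ and of $y+c+Lz$ define $O(M)$ hyperplanes in $\R^\ell$, and so $O(M^\ell)$ cells. Let $z'$ be an independent copy of $z$. By Cauchy--Schwarz, first over the cells and then over the fixed variables, the following event has probability $\Omega(\theta^2M^{-\ell})$: the points $z,z'$ share a box, and the points $y+c+Lz$ and $y+c+Lz'$ lie in $W$ and share a box.

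The map $y\mapsto y'=y+c+Lz$ is injective. So, with $y'$ uniform on $W$ and independent of everything else, there is probability $\Omega(\theta^2M^{-\ell})$ that $z'$ lies in the box of $z$ and $y'+L(z'-z)$ lies in the box of $y'$. Given $z$, the first condition has probability at most $(3/M)^\ell$. We can therefore fix $z$ and a box $W^*$ of $W$ so that
\[\P[y^*+Lz^*\in W^*]=\Omega(\theta^2).\]
Here $y^*$ is uniform on $W^*$, and $z^*=z'-z$ with $z'$ conditioned to lie in the box of $z$. The coordinates of $z^*$ are independent and have $\rho\le Mp$.

Repeat this in each of the $D$ directions. The target set becomes a single point, so $\P[v(u^*)=0]=\Omega(\theta^{2^D})$, where $u^*$ has independent coordinates with $\rho\le Mp$. Hence $\theta^{2^D}=O((Mp)^m)$.
\end{proof}

\subsection{Conditioning on a rare event}
If we condition on an event of probability $e^{-t}$, then Lemma \ref{lm:start}(a) loses a factor $e^{2k_0t}$. With many regular forms to choose from, the loss can be reduced to $e^{t/R}$ for any fixed $R$. Put $\eps_D=1/(10D2^D)$.

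\begin{lemma}\label{lm:key}
For all $D,R\ge1$ there is $k=k(D,R)$ with the following property. Let $v_1,\dots,v_m$ be regular $D$-linear forms in independent $p$-spread difference vectors $U$. Let $\Delta$ be sufficiently large in terms of the number of variables. Let $Z$ be an event determined by $U$, with
\[\P[Z]\ge e^{-t},\qquad t\le\eps_Dm\Delta,\qquad\min\{t,\log(1/p)\}\le R\Delta.\]
Then there are an index $i$ and an event $Y\subset Z$, with $\P[Y]\ge\P[Z]/(2m)$, such that the alternating sum $\lambda$ of $2k$ independent copies of $v_i(U)$ conditioned on $Y$ satisfies
\[\rho(\lambda)\le e^\Delta p^D.\]
\end{lemma}

We will use this together with the following consequence of Bochner's theorem and Jensen's inequality. If $\Psi$ is positive definite on $\F$ and $\Psi(0)=1$, then
\begin{equation}\label{eq:jensen}
\Psi(v_i(U))\ge\theta\ge0\text{ on }Y\quad\Longrightarrow\quad\E\Psi(\lambda)\ge\theta^{2k}.
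\end{equation}

\begin{proof}[Proof of Lemma \ref{lm:key}]
Suppose that no pair $(i,Y)$ works, and put $\kappa=e^{-\eps_D\Delta}$. Fix $i$ and $Y\subset Z$ with $\P[Y]\ge\P[Z]/(2m)$. Let $\nu$ be the law of $v_i(U)$ given $Y$. Then $a_j:=\|\nu^{*j}\|_2^2$ is the largest atom of the alternating sum of $2j$ copies, and is non-increasing in $j$. By assumption $a_k>e^\Delta p^D$. By Lemma \ref{lm:start}(a),
\[a_{k_0}\le\min\{1,\,C(2me^t)^{2k_0}p^D\}\le e^{(2k_0+D)R\Delta+\Delta}p^D.\]
Taking $k=k_0+\lceil(2k_0+D)R/\eps_D\rceil$, we find $j<k$ with $a_{j+1}\ge\kappa a_j$.

Let $\phi=\nu^{*j}$. Then $a_{j+1}=\E_{z,z'\sim\nu}\sum_y\phi(y)\phi(y+z-z')$, and the inner sum is at most $a_j$. So there are $c\in\R$ and $Y'\subset Y$, with $\P[Y']\ge\kappa\P[Y]/2$, such that
\[\sum_y\phi(y)\phi(y+c+v_i(U))\ge\kappa a_j/2\quad\text{on }Y'.\]
Deleting the values of $\phi$ below $\kappa a_j/8$ lowers this sum by at most $\kappa a_j/4$. Let $\pi$ be the probability distribution proportional to the square of what remains. Its support has size at most $8/(\kappa a_j)$, and Cauchy--Schwarz gives
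\begin{equation}\label{eq:piece}
|\operatorname{supp}\pi|\le8e^{-\Delta/2}p^{-D},\qquad\sum_y\min\{\pi(y),\pi(y+c+v_i(U))\}\ge\frac{\kappa^2}{32}\ \text{ on }Y'.
\end{equation}

For each $i$, remove such pieces $Y'$ from $Z$ until what is left has probability below $\P[Z]/(2m)$. There are at most $4m/\kappa$ pieces for each $i$, and at least half of $Z$ is covered for all $i$ at once. So we can choose one piece for each $i$ whose intersection has probability $\Omega(e^{-t}\kappa^m)$. For the corresponding $\pi_i$ and $c_i$, the product over $i$ of the sums in \eqref{eq:piece} has expectation $\Omega(e^{-t}\kappa^{3m})$.

With $W^\tau=\{\pi>\tau\}$, we have
\[\sum_y\min\{\pi(y),\pi(y+z)\}=\int_0^\infty|W^\tau\cap(W^\tau-z)|\,d\tau,\qquad\int_0^\infty|W^\tau|\,d\tau=1.\]
So this expectation is an average of probabilities covered by Lemma \ref{lm:shrink}, with $Q=8e^{-\Delta/2}p^{-D}$. Hence $e^{-t}\kappa^{3m}=O(\kappa^{5m})$. As $e^{-t}\ge\kappa^m$, this is impossible for large $\Delta$.
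\end{proof}

\section{Variables on Sets of Small Doubling}\label{sec:groups}

Two characters of large bias may owe their bias to unrelated parts of the supports. We remove this difficulty by changing the random variables, and then record two consequences.

\subsection{Changing the variables}
The pigeonhole step below is modelled on the treatment of large spectra by Bourgain, Glibichuk, and Konyagin \cite{BGK}. We use the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality in the following form \cite{TV}. If a finite set $S$ has at least $|S|^3/M$ additive quadruples, $M\ge2$, then some $X\subset S$ has $|X|\ge M^{-O(1)}|S|$ and $|2X-2X|\le M^{O(1)}|X|$, where $2X=X+X$.

\begin{lemma}\label{lm:groups}
There is $C=C(d)$ such that, for all $\eps\in(0,1)$ and $w$, there are $K,s_0$ with the following property. Let $T$ be $d$-linear in at most $w$ variables, and let each $x_c$ be a sum of $K$ independent copies of some $y_c$ with $\rho(y_c)\le p$. Suppose that $s\ge s_0$ and that $\Theta=\{b_T\ge e^{-s}\}$ has $\mu(\Theta)\ge p^d$. Then there are finite sets $X_c\subset\F$, one for each variable, and a set $\Theta'$ of characters, such that
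\[\frac{e^{-\eps s}}p\le|X_c|\le\frac{e^{Cs}}p,\qquad\K:=\prod_c\frac{|2X_c-2X_c|}{|X_c|}\le e^{\eps s},\qquad\mu(\Theta')\ge e^{-\eps s}\mu(\Theta).\]
Moreover, when each $x_c$ is taken uniform on $X_c$, the bias of $T$ is at least $e^{-(d+1)s}$ on $\Theta'$.
\end{lemma}

\begin{proof}
Let $\delta$ be small in terms of $d,\eps,w$, and let $C$ be the constant in \eqref{eq:level} below. Put $J=\lceil(C+1)/\delta\rceil$, $K=\lceil2(d+1)3^J/\delta\rceil$, and $\kappa_i=\exp(-3^{i-J}\delta s)$ for $0\le i\le J$.

We treat one direction at a time. Suppose that $j<d$ directions have been treated, that all difference vectors are $e^sp$-spread, and that the bias is at least $e^{-(j+1)s}$ on a set $\Theta_j$ of measure at least $e^{-s}p^d$. Let $v_c$ be the slices in the next direction, let $u$ denote the other difference vectors, and put $\gamma_c(a)=\chi(av_c(u))$. By \eqref{eq:bias} and the choice of $K$, for each $\chi\in\Theta_j$ the event
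\[|\E_{y_c}\gamma_c(y_c)|^2\ge2\kappa_0\quad\text{for all }c\]
has probability at least $e^{-(j+1)s}/2$. Choose $\chi$ uniformly in $\Theta_j$, and then $u$ conditioned on this event. Call the resulting law $\mathbf Q$.

For each $c$ in turn, we will find $X_c$ and condition $\mathbf Q$ on an event of probability $e^{-O(\delta s)}$ on which $|\E_{a\in X_c}\gamma_c(a)|\ge e^{-O(\delta s)}$. Throughout, $\mathbf Q$ has density at most $e^{O_d(s)}$ with respect to the law of independent $\chi\in\Theta_j$ and $u$. If $\mathbf Q[v_c(u)=0]\ge1/2$, condition on this event and take $X_c=[\lceil1/p\rceil]$. Otherwise, condition on $v_c(u)\ne0$ and let $g(a)=\E_{\mathbf Q}\gamma_c(a)$.

Call a set $S$ \emph{aligned} if $g(S)$ lies in one quadrant of $\mathbb C$. If $S$ is finite and aligned and $|g|\ge\kappa$ on $S$, then
\begin{equation}\label{eq:aligned}
\E_{\mathbf Q}\big|\E_{a\in S}\gamma_c(a)\big|\ge\kappa/2,\qquad\text{and so}\qquad\E_{a,a'\in S}\,g(a-a')\ge\kappa^2/4.
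\end{equation}
We claim that
\begin{equation}\label{eq:level}
\big|\{a:|g(a)|\ge e^{-s}\}\big|\le e^{Cs}/p\qquad\text{for some }C=C(d).
\end{equation}
It is enough to bound an aligned finite subset $S$ with $|S|\ge1/p$. Let $z$ be the difference of two independent uniform elements of $S$. By \eqref{eq:aligned} and the density bound, the non-negative quantity $\mathbf 1[v_c(u)\ne0]\,\E_z\chi(zv_c(u))$ has mean at least $e^{-O_d(s)}$ over independent $\chi\in\Theta_j$ and $u$. Its integral over all $\chi$ is at most $1/|S|$. So $|S|\le e^{O_d(s)}p^{-d}$, which suffices if $s\ge c_d\log(1/p)$, for any constant $c_d>0$. If $s<c_d\log(1/p)$ and $c_d$ is small, then Lemma \ref{lm:start}(b) applies and gives $p^d\le e^{O_d(s)}p^{d-1}/|S|$. This proves \eqref{eq:level}.

Let $P_i=\{|g|\ge\kappa_i\}$. Since $\E g(y_c-y_c')\ge2\kappa_0$, we have $|P_0|\ge\kappa_0/p$. By \eqref{eq:level}, some $i<J$ has $|P_{i+1}|\le e^{\delta s}|P_i|$. Take an aligned $S\subset P_i$ with $|S|\ge|P_i|/4$. By \eqref{eq:aligned}, a proportion at least $\kappa_i^2/8$ of the differences $a-a'$ from $S$ lie in $P_{i+1}$. So $S$ has at least $e^{-O(\delta s)}|S|^3$ additive quadruples, and there is $X_c\subset S$ with
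\[|X_c|\ge e^{-O(\delta s)}/p,\qquad|2X_c-2X_c|\le e^{O(\delta s)}|X_c|.\]
By \eqref{eq:aligned} again, $|\E_{a\in X_c}\gamma_c(a)|\ge\kappa_i/4$ with $\mathbf Q$-probability at least $\kappa_i/4$. We condition on this event.

Once every $c$ is treated, we have an event of probability $e^{-O(w\delta s)}$, under the original $\mathbf Q$, on which $\prod_c|\E_{a\in X_c}\gamma_c(a)|^2\ge e^{-O(w\delta s)}$. By \eqref{eq:bias}, the new bias is at least $e^{-(j+2)s}$ for a proportion $e^{-O(w\delta s)}$ of $\Theta_j$. This completes the step, and the lemma follows after $d$ steps.
\end{proof}

\subsection{Positive correlation}
For the rest of this section, each $x_c$ is uniform on $X_c$, and $\K$ is as above. Part (c) of the next lemma is an approximate form of the positive correlation of multilinear varieties, proved over finite fields by Lovett \cite{Lov}.

\begin{lemma}\label{lm:PC}
Let $X$ be the product of some of the sets $X_c$, let $x,x'$ be independent and uniform on $X$, let $z=x-x'$, and let $H$ be a linear subspace.
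\begin{enumerate}
\item[(a)] Every character $\gamma$ satisfies $\E[\gamma(z)\mid z\in H]\ge\K^{-1}|\E\gamma(x)|^2$.
\item[(b)] If $\Psi_1,\dots,\Psi_\ell$ are positive definite with values in $[0,1]$, then
\[\E\prod_a\Psi_a(z)\ge\Big(\P[z\in H]\prod_a\K^{-1}\,\E[\Psi_a(z)\mid z\in H]\Big)^2.\]
\item[(c)] Take any number of independent copies of the difference vector in each of the $d$ directions. Suppose that each $\Psi_a$ has values in $[0,1]$, depends on at most one copy from each direction, and is positive definite in each argument. Then $\E\prod_a\Psi_a\ge\prod_a(\K^{-2}\,\E\Psi_a)^{2^d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $X$ meets $N_H$ cosets of $H$, and let $S$ be a largest intersection of $X$ with a coset. Put $Y=(X-X+X)\cap(S+H)\supset S$. Translates of $Y$ by points in distinct cosets are disjoint, so $N_H|Y|\le|Y-X|\le\K|X|$. Thus
\begin{equation}\label{eq:cosets}
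\frac1{N_H}\le\P[z\in H]\le\frac{|S|}{|X|}\le\frac{|Y|}{|X|}\le\frac\K{N_H}.
\end{equation}
Summing over cosets $H'$ gives $\E\gamma(z)\mathbf 1_H(z)=\sum_{H'}|\E\gamma(x)\mathbf 1_{H'}(x)|^2\ge|\E\gamma(x)|^2/N_H$. This proves (a).

For (b), fix $x_0\in S$. Given $z\in H$, the point $x_0-z$ lies in $Y$, and by \eqref{eq:cosets} its atoms are at most $\K/|Y|$. Hence $\E_{y\in Y}\Psi_a(x_0-y)\ge\K^{-1}\E[\Psi_a(z)\mid z\in H]$. Write $\Psi_a(x-y)=\langle e_a(x),e_a(y)\rangle$ with vectors of norm at most one. Cauchy--Schwarz in the tensor product gives
\[\Big(\E_{x_0\in S}\prod_a\E_{y\in Y}\Psi_a(x_0-y)\Big)^2\le\Big\|\E_{x_0\in S}\bigotimes_ae_a(x_0)\Big\|^2=\E_{x_0,x_1\in S}\prod_a\Psi_a(x_0-x_1).\]
As $|S|/|X|\ge\P[z\in H]$, part (b) follows.

For (c), average over all copies in one direction. The product factors over these copies, and (b), with $H$ the whole space, applies to each factor. This replaces every $\Psi_a$ by the square of $\K^{-1}$ times its partial average. Partial averages satisfy the same hypotheses, so we may apply Jensen's inequality and pass to the next direction.
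\end{proof}

For a multilinear form $F$, the function $\mathbf 1[F=0]=\int\chi(F)\,d\mu$ is positive definite in each argument. So are its partial averages, and those of $\chi(F)$.

\subsection{Bounding the number of values}
Let $F$ be a $j$-linear form in difference vectors $U_1,\dots,U_j$ as above, with $j\le d$. Let $\mathcal C(F,L)$ be the set of points $u$ in their support such that
\[\P[F(U_J,u_{J^c})=0]\ge p^L\qquad\text{for every non-empty }J\subset[j].\]
Here the directions in $J$ are random and the others are fixed at $u$.

\begin{lemma}\label{lm:values}
If $p\le1/2$ and $\K\le1/p$, then $F$ takes at most $p^{-O_{d,L}(1)}$ values on $\mathcal C(F,L)$.
\end{lemma}

\begin{proof}
Implied constants depend only on $d$ and $L$. Write $U_j=x-x'$ with $x$ uniform on $X$. If $j=1$ and $\mathcal C(F,L)\ne\emptyset$, then \eqref{eq:cosets} with $H=\ker F$ shows that $F$ takes at most $\K p^{-L}$ values on $X$. The claim follows in this case.

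Let $j>1$ and $u=(u',u_j)\in\mathcal C(F,L)$. For $J\subset[j-1]$, possibly empty, put $\Psi_J(z)=\P[F(U_J,u'_{J^c},z)=0]$. Each $\Psi_J(U_j)$ has mean at least $p^L$. By Lemma \ref{lm:PC}(b), there are at least $p^{O(1)}|X|$ points $z\in X-X$ at which every $\Psi_J(z)\ge p^{O(1)}$. For these points $F(u',z)=0$, and so $F(u',z+u_j)=F(u)$.

For $J\ne\emptyset$ we also have $\Psi_J(u_j)\ge p^L$. Lemma \ref{lm:PC}(c), applied to the two vanishing events, gives $\Psi_J(z+u_j)\ge p^{O(1)}$. Therefore, for some $L'=O(1)$ and at least $p^{O(1)}|X|$ points $z'\in2X-2X$, the number $F(u)$ is a value of $F(\cdot,z')$ on $\mathcal C(F(\cdot,z'),L')$. By induction each $z'$ accounts for $p^{-O(1)}$ values, and there are at most $\K|X|$ points $z'$ in all. Double counting completes the proof.
\end{proof}

\section{Characters of Large Bias}\label{sec:large}

It remains to prove Theorem \ref{thm:moment}. From now on $D=d-1$, and the directions are numbered $0,\dots,D$. The main step is the following bound.

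\begin{proposition}\label{prop:large}
For all $d\ge2$ and $\eta\in(0,1)$ there is $m$ such that, for every $w$, there are $K,s_0$ with the following property. Let $T$ be $d$-linear in at most $w$ variables, with regular slices $v_1,\dots,v_m$ in direction $0$, and let the difference vectors be $p$-spread. Then
\[\mu\{b_T^{(K)}\ge e^{-s}\}\le e^{\eta s}p^d\qquad\text{for all }s\ge s_0.\]
\end{proposition}

Suppose that this fails for some $s\ge s_0$, and put $h=\log(1/p)$. Then $s<dh/\eta$, so $h$ is large when $s_0$ is. Apply Lemma \ref{lm:groups} with a small $\eps$, to be chosen after $m$, and work with the new variables. They are $p'$-spread with $p'=e^{\eps s}p$, and
\begin{equation}\label{eq:setup}
\K\le e^{\eps s},\qquad\mu(\Theta')\ge e^{(\eta-\eps)s}p^d,\qquad b_T\ge e^{-(d+1)s}\ \text{ on }\Theta'.
\end{equation}
We derive a contradiction separately for $s\le c_1h$ and for $s>c_1h$. The constant $c_1=c_1(d,\eta)\in(0,1)$ is determined by the first case.

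\subsection{Bounding $s$ small}
Suppose that $s\le c_1h$. We will find many numbers $\lambda$ at which a fixed tuple of characters is biased, and compare with the number that Lemma \ref{lm:SP} allows.

Let $x_1,\dots,x_m$ be the variables in direction $0$, and put
\[\psi_i(\chi,\lambda)=|\E\chi(\lambda x_i)|^2,\qquad g_i(\lambda)=\E_{\chi\in\Theta'}\psi_i(\chi,\lambda).\]
Set $\ell=19$, $t=2^{d+1}\ell(d+3)s$, $\Delta=\eta s/4$, and $R=t/\Delta$, and let $k=k(D,R)$. Note that $R$ and $k$ depend only on $d$ and $\eta$. We require $m\ge\max\{2R/\eps_D,\,4kR\}$.

Let $\kappa=e^{-5kt/\ell}$ and $P_i=\{g_i\ge\kappa\}$. Let $\theta\ge\kappa/2$, and let $S$ be a finite subset of $\{g_i\ge\theta\}$. Then $\E_{\lambda\in S}\psi_i(\chi,\lambda)\ge\theta/2$ on a set of measure at least $\theta\mu(\Theta')/2$. If $c_1$ is small, then $p'\le c(\theta/2)^8$, with $c$ as in Lemma \ref{lm:SP}. That lemma gives $|S|=O(\theta^{-18}\max\{1,p'/\mu(\Theta')\})$. Summing over dyadic $\theta$,
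\begin{equation}\label{eq:popular}
\sum_{\lambda\in P_i}g_i(\lambda)^\ell=O\big(\max\{1,p'/\mu(\Theta')\}\big).
\end{equation}

Now fix $\chi_1,\dots,\chi_\ell\in\Theta'$, and let $\Psi_i(\lambda)=\prod_a\psi_i(\chi_a,\lambda)$ and $U=(U_1,\dots,U_D)$. By \eqref{eq:setup} and Lemma \ref{lm:PC}(c), $\E\prod_i\Psi_i(v_i(U))\ge e^{-t/2}$. So there are an event $Z$ with $\P[Z]\ge e^{-t}$, and a fixed set of at least $m/2$ indices $i$, such that $\Psi_i(v_i(U))\ge e^{-2t/m}$ on $Z$ for these indices. Lemma \ref{lm:key} and \eqref{eq:jensen} give an index $i$ and a random variable $\lambda$ with
\[\rho(\lambda)\le e^\Delta p'^D,\qquad\E\Psi_i(\lambda)\ge e^{-4kt/m}\ge e^{-\Delta}.\]
Let $\lambda_i$ be the alternating sum of $2k$ unconditioned copies of $v_i(U)$. The event $Y$ in Lemma \ref{lm:key} has probability at least $e^{-2t}$, so the law of $\lambda$ is at most $e^{4kt}$ times that of $\lambda_i$. Therefore
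\[e^{-\Delta}\le\sum_{i=1}^m\Big(e^{4kt}\,\E\big[\Psi_i(\lambda_i)\mathbf 1[\lambda_i\notin P_i]\big]+e^\Delta p'^D\sum_{\lambda\in P_i}\Psi_i(\lambda)\Big).\]
Average this over independent uniform $\chi_1,\dots,\chi_\ell\in\Theta'$, which turns $\Psi_i$ into $g_i^\ell$. By \eqref{eq:setup}, \eqref{eq:popular}, and $p\le e^{-s}$,
\[e^{-\eta s/4}=O_m\big(e^{-kt}+e^{(\eta/4+(d+1)\eps-\eta)s}\big).\]
This is false when $\eps$ is small and $s$ is large.

\subsection{Bounding $s$ large}
Suppose that $c_1h<s<dh/\eta$. Lemma \ref{lm:SP} no longer bounds the sets $P_i$. We instead restrict direction $0$ to subspaces on which $T$ takes few values, and share the cost of this restriction among many copies of the other directions.

Put $\sigma=c_1\eta/2$ and $\eps'=d\eps/\eta$. Below, $A_1,A_2$ and all implied constants depend only on $d$ and $\eta$. By \eqref{eq:setup} and Lemma \ref{lm:groups},
\[\mu(\Theta')\ge p^{d-\sigma},\qquad\K\le p^{-\eps'},\qquad p^{-1+\eps'}\le|X_c|\le p^{-O(1)}.\]
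Moreover, $b_T\ge p^{O(1)}$ on $\Theta'$, and hence $\P[T=0]=\int b_T\,d\mu\ge p^{O(1)}$. Let
\[g(\lambda)=\E_{\chi\in\Theta'}\chi(\lambda),\qquad G=|g|^2.\]
The function $G$ is positive definite, and Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_\lambda G(\lambda)=1/\mu(\Theta')\le p^{\sigma-d}.
\end{equation}

Let $k=k(d,4/\sigma)$, and fix $\theta>0$ with $160\theta\le\eps_d\sigma$ and $36k\theta<\sigma/2$. We will choose integers $M$, $\ell$, $B$ in this order, and take $m=2BM^D$. We may take $B$ large enough for the previous subsection as well.

Split direction $0$ into $B$ blocks of size $2M^D$. Block $\beta$ has a subtensor $T_\beta$ and a difference vector $z_\beta$. Take $M$ independent copies $u_j^1,\dots,u_j^M$ of each $U_j$, $j\in[D]$. Write $u$ for the whole collection, and put $u_e=(u_1^{e_1},\dots,u_D^{e_D})$ for $e\in[M]^D$.

\begin{lemma}\label{lm:regular}
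The $BM^D$ forms $F_{\beta,e}=T_\beta(z_\beta,u_e)$ are regular.
\end{lemma}

\begin{proof}
Call $\beta$ degenerate at $u$ if the $M^D$ linear functionals $T_\beta(\cdot,u_e)$ are dependent. Each non-degenerate block imposes $M^D$ independent conditions on $z_\beta$. So it suffices to show that, for every set $\mathcal B$ of blocks, the points $u$ at which all of $\mathcal B$ is degenerate have codimension at least $M^D|\mathcal B|$.

At such a point there are non-zero vectors $c^\beta$ with $\sum_ec_e^\beta v_i(u_e)=0$ for all $i\in\beta\in\mathcal B$. Fix these vectors, and restrict to the subspace $u_j^a=\tau_{ja}y_j$, where the $\tau_{ja}$ are generic scalars. The equations become $v_i(y)=0$, and so have codimension $2M^D|\mathcal B|$. As they are homogeneous, their codimension before restriction is at least as large. Up to scaling, the vectors $c^\beta$ range over a variety of dimension at most $M^D|\mathcal B|$, and the claim follows.
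\end{proof}

We now show that many of the values $G(F_{\beta,e})$ are large at the same time.

\smallskip\noindent\emph{Step 1: an event for $u$.}
For $J\subset[D]$, let $\Omega_{e,J}(u)=\P[T(U_0,U_J,(u_e)_{J^c})=0]$, where $U_0$ and $U_J$ are fresh copies. Each $\Omega_{e,J}$ has mean $\P[T=0]$. When $J\ne\emptyset$, it depends on $(e,J)$ only through the \emph{face} $(J,e_{J^c})$, and there are at most $2^DM^{D-1}$ faces.

Let $\chi_1,\dots,\chi_\ell\in\Theta'$. Apply Lemma \ref{lm:PC}(c) to the functions $\E_{U_0}\chi_a(T(U_0,u_e))$, to $\ell$ copies of each $\Omega_{e,\emptyset}$, and to $\ell M$ copies of the function of each face. These are $O(\ell M^D)$ functions, each of mean at least $p^{O(1)}$. So their product is at least $p^{A_1\ell M^D}$ on an event $Z_0$ of probability at least $p^{A_1\ell M^D}$. In particular, on $Z_0$,
\begin{gather}
\prod_\beta\prod_{a,e}\E_{z_\beta}\chi_a(F_{\beta,e})\ge p^{A_1\ell M^D},\label{eq:Z1}\\
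\Omega_{e,J}\ge p^{A_1M^D}\ \text{ for all }e,J,\qquad\prod_{\text{faces}}\Omega_{e,J}\ge p^{A_1M^{D-1}}.\label{eq:Z2}
\end{gather}

\smallskip\noindent\emph{Step 2: a subspace for each block.}
Fix $u\in Z_0$ and $\beta$. By \eqref{eq:bias} and Fourier inversion, replacing $T$ by $T_\beta$ can only increase $\Omega_{e,J}$. For each face, consider the function $z\mapsto\P[T_\beta(z,U_J,(u_e)_{J^c})=0]$. By \eqref{eq:Z2} and Lemma \ref{lm:PC}(b), there is $A_2\ge\max\{A_1,1\}$ such that, with probability at least $p^{A_2M^{D-1}}$, all of these functions are at least $p^{A_2M^{D-1}}$ at $z=z_\beta$. Call such points $z$ good, and let $H_\beta(u)$ be their span over $\F$. Then
\begin{equation}\label{eq:H}
\P[z_\beta\in H_\beta(u)]\ge p^{A_2M^{D-1}}\ge p^{\theta M^D},
\end{equation}
where we now fix $M=\lceil A_2/\theta\rceil$. For every good $z$ and every $e$, the point $(z,u_e)$ lies in $\mathcal C(T_\beta,A_2M^D)$. Let $V_\beta$ be the set of values of $T_\beta$ on this set. It depends neither on $u$ nor on the characters $\chi_a$.

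\smallskip\noindent\emph{Step 3: choosing the characters.}
A \emph{type} for $\beta$ is a subspace $H$ together with a linear functional $\Lambda$ on $H$, such that $H$ has a basis in the support of $z_\beta$ which $\Lambda$ maps into $V_\beta$. Thus $H_\beta(u)$ with the restriction of $T_\beta(\cdot,u_e)$ is a type. By Lemma \ref{lm:values}, each block has at most $p^{-A_3}$ types, where $A_3$ depends only on $d,\eta,M$. Fix $\ell=\lceil(A_3+3)/\theta\rceil$ and $B\ge2A_1\ell M^D$.

To a type we attach the function $\psi(\chi)=\E[\chi(\Lambda(z_\beta))\mid z_\beta\in H]$, which is non-negative by Lemma \ref{lm:PC}(a). Call the type \emph{rare} if $\E_{\chi\in\Theta'}\psi(\chi)<p^\theta$. Choose $\chi_1,\dots,\chi_\ell$ independently and uniformly in $\Theta'$. By Markov's inequality, the probability that some rare type has $\prod_a\psi(\chi_a)\ge p^2$ is at most $Bp^{-A_3+\theta\ell-2}<1$. We fix characters for which this does not happen.

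Let $u\in Z_0$. By \eqref{eq:Z1}, at least $B/2$ blocks satisfy $\prod_{a,e}\E_{z_\beta}\chi_a(F_{\beta,e})\ge p$. For such a block and any $e$, Lemma \ref{lm:PC}(a) shows that the corresponding type has $\prod_a\psi(\chi_a)\ge p\K^{-\ell}\ge p^2$, provided $\eps'\le1/\ell$. So this type is not rare, that is,
\begin{equation}\label{eq:common}
\E\big[g(F_{\beta,e})\mid z_\beta\in H_\beta(u)\big]\ge p^\theta\qquad\text{for all }e.
\end{equation}

\smallskip\noindent\emph{Step 4: the contradiction.}
For the same $u$ and $\beta$, combine \eqref{eq:H}, \eqref{eq:common}, and Lemma \ref{lm:PC}(b). If $\eps'\le\theta$, this gives
\[\E_{z_\beta}\prod_eG(F_{\beta,e})\ge\Big(p^{\theta M^D}\big(\K^{-1}p^{2\theta}\big)^{M^D}\Big)^2\ge p^{8\theta M^D}.\]
So the product is at least $p^{9\theta M^D}$ with probability at least $p^{9\theta M^D}$. When this happens, $G(F_{\beta,e})\ge p^{18\theta}$ for at least half of all $e$.

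The vectors $z_\beta$ are independent, and $\P[Z_0]\ge p^{B/2}\ge p^{\theta BM^D/2}$. There are only $2^{BM^D}$ sets of pairs $(\beta,e)$, and $p$ is small. By the pigeonhole principle, there are a set $\mathcal E$ of at least $BM^D/4$ pairs and an event $Z$ such that
\[\P[Z]\ge p^{10\theta BM^D}\ge p^{40\theta|\mathcal E|},\qquad G(F_{\beta,e})\ge p^{18\theta}\ \text{ on $Z$ for all }(\beta,e)\in\mathcal E.\]
The forms indexed by $\mathcal E$ are regular by Lemma \ref{lm:regular}. They are $d$-linear in $p^{1-\eps'}$-spread difference vectors, once the copies in each direction are concatenated. By the choice of $\theta$, Lemma \ref{lm:key} applies in degree $d$ with $t=40\theta|\mathcal E|h$, $\Delta=\sigma h/4$, and $R=4/\sigma$. Together with \eqref{eq:jensen} and \eqref{eq:parseval}, it gives a random variable $\lambda$ with
\[p^{36k\theta}\le\E G(\lambda)\le\rho(\lambda)\,p^{\sigma-d}\le p^{3\sigma/4-d\eps'}\le p^{\sigma/2},\]
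provided $\eps'\le\sigma/(4d)$. This contradicts $36k\theta<\sigma/2$, and completes the proof of Proposition \ref{prop:large}. \qed

\subsection{Proof of Theorem \ref{thm:moment}}
Take $m$ from Proposition \ref{prop:large} with $\eta=q/2$. Put $w=m+mD^m$, take the corresponding $K$ and $s_0$, and let $r=K^d(mD^m+1)$. By Lemma \ref{lm:tree}, and since passing to a subtensor can only increase the bias, it suffices to bound $\int(b^{(K)}_{T'})^q\,d\mu$ for a tensor $T'$ to which the proposition applies. For all $s\ge0$, the proposition gives $\mu\{b_{T'}^{(K)}\ge e^{-s}\}\le e^{q(s+s_0)/2}p^d$. Therefore
\[\int\big(b_{T'}^{(K)}\big)^q\,d\mu=\int_0^\infty qe^{-qs}\,\mu\{b_{T'}^{(K)}\ge e^{-s}\}\,ds\le2e^{qs_0/2}\,p^d,\]
as required. \qed

\end{document}
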